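\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\newtheorem{prob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{{\bf P}}
\newcommand{\CC}{{\bf C}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\GG}{{\mathcal G}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\SL}{SL}

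\begin{document}
\title[Spherical objects and autoequivalences of local $\PP^n$]{On spherical
objects and the derived autoequivalences of local projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be the total space of the canonical bundle of $\PP^n$, where $n\geq2$.
We show that every spherical object supported on the zero section is obtained
from the structure sheaf of the zero section by spherical twists along that sheaf,
tensor products with line bundles and shifts. We then show that the group of
Fourier--Mukai autoequivalences of $D^b(Y)$ is
$(\ZZ*\ZZ/(n+1))\times\ZZ\times\Aut(Y)$. The proofs do not use stability
conditions. They rest on the highest weights of a copy of $\SL_2$ acting on a
minimal model of the object. In the last section we find generators for the
autoequivalence group of the crepant resolution of a canonically or
anticanonically polarized variety with singular points of type
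$\frac1{n+1}(1,\ldots,1)$.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

All varieties in this paper are complex, and all equivalences are exact and
$\CC$-linear. Fix $n\geq2$ and set $N=n+1$. We will study the total space $Y$ of
$\OO_{\PP^n}(-N)$, often called \emph{local $\PP^n$}. It is a Calabi--Yau variety
of dimension $N$. Contracting the zero section $P\subset Y$ exhibits it as the
crepant resolution of $\CC^N/\mu_N$, where $\mu_N$ acts by scalars. We write
$D^b(Y)$ for the bounded derived category of coherent sheaves, and
$\DD\subset D^b(Y)$ for the full subcategory of objects supported
set-theoretically on $P$.

An object $X\in\DD$ is \emph{spherical} if $\Ext^i(X,X)$ is $\CC$ for $i=0,N$ and
is zero otherwise. By Seidel and Thomas \cite{ST}, such an object defines an
autoequivalence $T_X$, the \emph{twist} along $X$, with
$$T_X(E)=\Cone\big({\rm RHom}(X,E)\otimes X\to E\big).$$
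The sheaf $\OO_P$ is spherical. Thus the group $\Aut D^b(Y)$ of Fourier--Mukai
autoequivalences contains the subgroup $\Gamma$ generated by
$$T=T_{\OO_P}\qquad\hbox{and}\qquad L=-\otimes\OO_Y(1).$$
It also contains the shifts and $\Aut(Y)$. Mirror symmetry interprets $\Gamma$ as
a monodromy group, but does not prove that nothing else occurs. This is the problem
we address.

\begin{prob}\label{prob}
Determine all spherical objects of $\DD$, and determine the group $\Aut D^b(Y)$.
\end{prob}

For a smooth projective variety with ample or antiample canonical bundle, the
autoequivalences were found by Bondal and Orlov \cite{BO}. In the Calabi--Yau
case the published results mostly concern dimensions two and three. Ishii and
Uehara \cite{IU} treat resolutions of surface singularities of type $A$, which
include local $\PP^1$. See also \cite{BB} for K3 surfaces of Picard rank one, and
\cite{AS, BDL, HW} for other classifications of spherical objects. The work
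closest to ours is that of Bayer and Macr\`i \cite{BM} on the case $n=2$. They
show that the autoequivalences of $\DD$ which preserve a distinguished component
of the space of stability conditions form the group
$\Gamma_1(3)\times\ZZ\times\Aut(\widehat Y)$, where $\widehat Y$ is the completion
of $Y$ along $P$. They conjecture that there are no others. Their argument depends
on the Dr\'ezet--Le Potier classification of stable sheaves on $\PP^2$. For
$n\geq3$ we know of no earlier answer to either part of Problem \ref{prob}.

We solve both parts in every dimension. The following theorem is proved in
\S\ref{lowering}.

\begin{mainthm}\label{sphthm}
Every spherical object of $\DD$ is isomorphic to $\gamma(\OO_P)[k]$ for some
$\gamma\in\Gamma$ and $k\in\ZZ$.
\end{mainthm}

From it we deduce, in \S\ref{autsect}:

\begin{mainthm}\label{autthm}
For every $n\geq2$ the following hold:
\begin{itemize}
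\item[(a)] $\Gamma=\langle T,L\mid (TL)^{n+1}=1\rangle\cong\ZZ*\ZZ/(n+1)$;
\item[(b)] $\Aut D^b(Y)=\Gamma\times\ZZ\times\Aut(Y)$, where $\ZZ$ is generated by
the shift.
\end{itemize}
\end{mainthm}

By the McKay correspondence, this also computes the derived Picard group of the
skew group algebra $\CC[x_0,\ldots,x_n]\#\mu_{n+1}$.

The local result has consequences for projective varieties. The next theorem,
proved in \S\ref{appls}, is an analogue in higher dimension of the theorem of
Ishii and Uehara \cite{IU} on surfaces of general type.

\begin{mainthm}\label{projthm}
Let $W$ be a normal projective variety of dimension $N\geq3$, each of whose
singular points is analytically isomorphic to the vertex of $\CC^N/\mu_N$. Assume
that $\omega_W$ or $\omega_W^{-1}$ is ample. Let $Z\to W$ be the blow up of the
singular points, with exceptional divisors $P_1,\ldots,P_r$. Then:
\begin{itemize}
\item[(a)] the twists along the sheaves $\Omega^a_{P_i}(a)$, for $1\leq i\leq r$
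and $0\leq a<N$, generate a normal subgroup $B\subset\Aut D^b(Z)$, which is a
direct product of $r$ free groups of rank $N$;
\item[(b)] $\Aut D^b(Z)$ is generated by $B$, $\Aut(Z)$, $\Pic(Z)$ and the shift.
\end{itemize}
\end{mainthm}

As in \cite{IU} and \cite{AS}, we attach a complexity to each spherical object and
find a twist which lowers it. What is new is the complexity we use. A spherical
object is rigid, so it can be made equivariant for the copy of $\SL_2$ acting on
two of the $N$ coordinates. Its self-extensions are then trivial representations,
so every part of positive weight of its endomorphism complex is acyclic. This
$\SL_2$ acts on the exterior algebra of $\CC^N$ with weights $-1,0,1$ only. Hence
the part of highest weight has a simple form, whatever $n$ is, and its acyclicity
tells us which twist to apply.

In Section \ref{models} we describe $\DD$ by twisted complexes over an exterior
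algebra and construct the equivariant structures. In Section \ref{main} we carry
out the reduction, arrange the spherical objects in a tree, and compute
$\Aut D^b(Y)$. Section \ref{appls} contains the application to projective
varieties.

\section{Twisted complexes and weights}\label{models}

\subsection{The McKay correspondence}\label{mckay}

We recall some standard facts; see for example \cite{Br}. Let $V=\CC^N$, let
$\PP^n$ be the space of lines in $V$, and let $R=\CC[V]$. The bundle
$\OO_Y\oplus\cdots\oplus\OO_Y(n)$ is tilting, with endomorphism algebra
$\Pi=R\#\mu_N$. It gives an equivalence of $D^b(Y)$ with the bounded derived
category of finitely generated $\Pi$-modules, that is, of $\mu_N$-equivariant
coherent sheaves on $V$. Under this equivalence:
\begin{itemize}
\item the $\OO_Y(i)$, $0\leq i\leq n$, become the twists of $R$ by the characters
of $\mu_N$;
\item for $y\notin P$, the skyscraper $\OO_y$ becomes the structure sheaf of a free
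orbit;
\item $\DD$ becomes the subcategory of objects supported at the origin.
\end{itemize}
Let $\mathcal A\subset\DD$ be the abelian category of equivariant sheaves supported
at the origin. It has $N$ simple objects $S_a$, $a\in\ZZ/N$, and they generate
$\DD$ as a triangulated category. On $Y$ they are
$$S_{-a}=\Omega_P^a(a)[a],\qquad 0\leq a\leq n.$$
The Koszul resolution gives
$$A_{ab}:=\Ext^*(S_a,S_b)=\bigoplus_{k\equiv b-a\ ({\rm mod}\ N)}\Lambda^kV,$$
where $\Lambda^kV$ has degree $k$ and composition is the wedge product. Thus
$A_{aa}=\CC\oplus\CC\omega$, where $\omega$ spans $\Lambda^NV$. For $a\neq b$, the
space $A_{ab}$ is a single $\Lambda^kV$ with $0<k<N$.

Each $S_a$ is spherical, and we write $T_a$ for its twist. We will use the standard
formulas $T_X(X)\cong X[1-N]$ and $\Phi T_X\Phi^{-1}\cong T_{\Phi(X)}$, the latter
for a Fourier--Mukai equivalence $\Phi$ (see \cite{ST} and \cite[Chapter 8]{Hu}).

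\begin{lem}\label{rotation}
Let $\tau=TL$. Then $\tau(S_a)\cong S_{a-1}$ and $\tau T_a\tau^{-1}\cong T_{a-1}$
for all $a$. In particular, the $T_a$ generate a normal subgroup $F$ of $\Gamma$.
\end{lem}

\begin{proof}
For a sheaf $E$ on $P$ we have
$\Ext_Y^i(\OO_P,E)=H^i(E)\oplus H^{i-1}(E(-N))$. Let $E=\Omega^a_P(a+1)$ with
$0\leq a<n$. By Bott's formula the only nonzero group is
$H^0(E)=\Lambda^{a+1}V^*$. The evaluation map is onto with kernel
$\Omega_P^{a+1}(a+1)$, so $\tau(S_{-a})\cong S_{-a-1}$. For $a=n$ we have
$L(S_{-n})=\OO_P[n]$ and $T(\OO_P[n])\cong\OO_P=S_0$. The rest follows because
$\Gamma$ is generated by $T=T_0$ and $\tau$.
\end{proof}

\subsection{Minimal models and twists}\label{minimal}

Let $X=(X_a)$ and $X'=(X'_a)$ be families of finite dimensional graded vector
spaces indexed by $\ZZ/N$. We set
$$\hom(X,X')=\bigoplus_{a,b}\Hom_\CC(X_a,X'_b)\otimes A_{ab},$$
with the total grading, and with composition defined by the Koszul sign rule. The
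terms of positive exterior degree form a nilpotent ideal $\rad(X,X')$.

\begin{defn}
A \emph{twisted complex} is a family $X$ together with an element
$\delta\in\hom^1(X,X)$ such that $\delta^2=0$. It is \emph{minimal} if
$\delta\in\rad(X,X)$.
\end{defn}

With the differential $f\mapsto\delta'f-(-1)^{|f|}f\delta$, twisted complexes form
a dg category $\TT$ having shifts and cones. Contraction defines a
$\mu_N$-equivariant quasi-isomorphism from $\Lambda V$ to the endomorphism dg
algebra of the Koszul complex. Hence, by \cite{BK}, $\DD$ is equivalent to a full
triangulated subcategory of the homotopy category $H^0(\TT)$. Here $S_a$
corresponds to the family with $X_a=\CC$ and $X_b=0$ for $b\neq a$. We identify
$\DD$ with its essential image, so that $\Ext^*(X,X')=H^*(\hom(X,X'))$.

Let $\bar\delta$ be the part of $\delta$ of exterior degree $0$. It is a
differential on each $X_a$, and $X\mapsto H^*(X_a,\bar\delta)$ is a functor on
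$H^0(\TT)$. Every $X$ is homotopy equivalent to a minimal twisted complex with
underlying spaces $H^*(X_a,\bar\delta)$. To see this, regard $X$ as a dg module over
$\bigoplus A_{ab}$ which is projective as a graded module, and choose graded
complements $C_a\subset X_a$ to $\ker\bar\delta$. The submodule generated by the
$C_a$ and the $\delta C_a$ is contractible, and by Nakayama's lemma it is a summand
as a graded module. The quotient is the required \emph{minimal model}.

The twists are given by the formulas of \cite{ST}:
\begin{equation}\label{twists}
\begin{aligned}
T_aX&=\Cone\big(\hom(S_a,X)\otimes S_a\to X\big),\\
T_a^{-1}X&=\Cone\big(X\to\hom(X,S_a)^*\otimes S_a\big)[-1].
\end{aligned}
\end{equation}

\begin{lem}\label{twistlem}
Let $X$ be minimal, and let $X^\pm$ be the minimal model of $T_a^{\pm1}X$. Then
$X^\pm_b=X_b$ for $b\neq a$, and
$$X^+_a=H^*(\rad(S_a,X))[1],\qquad X^-_a=H^*(\rad(X,S_a))^*[-1].$$
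\end{lem}

\begin{proof}
The first claim is clear from \eqref{twists}. For $T_aX$, the complex with
differential $\bar\delta$ at the index $a$ is the cone of the projection
$\hom(S_a,X)\to X_a$. This projection is onto with kernel $\rad(S_a,X)$, which
gives the formula for $X_a^+$. For $X_a^-$ use the dual of the projection
$\hom(X,S_a)\to X_a^*$.
\end{proof}

\subsection{Equivariant structures}\label{equivariant}

Write $V=\CC x\oplus\CC y\oplus U$, and let $\SL_2\subset\SL(V)$ act in the standard
way on $\CC x\oplus\CC y$ and trivially on $U$. Given a finite dimensional
representation $E$ of $\SL_2$, we denote by $E^{(j)}$ the subspace of weight $j$
for the diagonal torus. We denote by $\wt E$ the largest weight, with
$\wt0=-\infty$. Recall that $E^*\cong E$, and that the Weyl element maps
$E^{(-j)}$ isomorphically to $E^{(j)}$. We take $x$ of weight $1$ and $y$ of weight
$-1$. The weights of $\Lambda V$ are $-1,0,1$, and
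$(\Lambda^kV)^{(1)}=x\wedge\Lambda^{k-1}U$. Since $\dim U=N-2$, we obtain
\begin{equation}\label{weights}
\wt A_{aa}=0,\qquad \wt A_{ab}=1\quad\hbox{for }a\neq b.
\end{equation}

Let $G$ be $\SL_2$ or $\SL(V)$. A twisted complex is \emph{$G$-equivariant} if each
$X_a$ is a graded representation of $G$ and $\delta$ is invariant for the diagonal
action on $\hom(X,X)$. If $X$ and $X'$ are equivariant, then $\hom(X,X')$ is a
complex of representations. The formulas \eqref{twists} preserve equivariance. So
does passage to the minimal model, since the $C_a$ can be chosen invariant. Thus
Lemma \ref{twistlem} holds for representations. If $G$ is not mentioned, we mean
$G=\SL_2$.

That rigidity implies equivariance is a familiar principle; see \cite{Po} for the
case of exceptional objects. We prove the version we need.

\begin{lem}\label{eqlem}
A minimal twisted complex $X$ with $\Ext^1(X,X)=0$ is isomorphic to an equivariant
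minimal twisted complex.
\end{lem}

\begin{proof}
Let $\GG$ be the group of units of the algebra $\hom^0(X,X)$. Its unipotent radical
is $1+\rad^0(X,X)$. The group $\GG_0$ of graded automorphisms of the family $(X_a)$
is a Levi factor. Let $\SL_2$ act on $\hom(X,X)$ through $\Lambda V$ alone. Then
$\GG\rtimes\SL_2$ is a linear algebraic group with Levi factor $\GG_0\times\SL_2$,
and it acts on the variety
$$\mathcal M=\{\eta\in\rad^1(X,X):\eta^2=0\}.$$

A tangent vector to $\mathcal M$ at $\delta$ is a $1$-cocycle, hence a coboundary,
hence tangent to the orbit $\GG\delta$. So $\GG\delta$ is open in $\mathcal M$.
Therefore $\{g\in\SL_2:g\delta\in\GG\delta\}$ is an open subgroup, and so it is all
of $\SL_2$. This means that the stabilizer of $\delta$ in $\GG\rtimes\SL_2$ maps
onto $\SL_2$. Since $\SL_2$ is semisimple and simply connected, this surjection has
a homomorphic section $s$.

By Mostow's theorem \cite{Mo}, any reductive subgroup is conjugate into a given Levi
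factor by an element of the unipotent radical. After replacing $\delta$ by a
$\GG$-conjugate, we may thus assume that $s(g)=(\lambda(g),g)$ for a homomorphism
$\lambda:\SL_2\to\GG_0$. This $\lambda$ is the desired action on the spaces $X_a$.
\end{proof}

\section{Spherical objects and autoequivalences}\label{main}

\subsection{Lowering the highest weight}\label{lowering}

In this subsection $X$ is an equivariant minimal twisted complex which is
spherical. We set
$$m=m(X)=\max_a\wt X_a,\qquad \mu=\mu(X)=\sum_a\dim X_a^{(m)}.$$
Note that $m\geq0$. Each $\Ext^i(X,X)$ has dimension at most one, so it is a trivial
representation. Hence
\begin{equation}\label{acyclic}
\hom(X,X)^{(j)}\ \hbox{ is acyclic for every } j>0.
\end{equation}
We will apply this first with $j=2m+1$ and then with $j=2m$.

\begin{lem}\label{unique}
There is exactly one index $a$ with $\wt X_a=m$.
\end{lem}

\begin{proof}
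Suppose there are at least two. By \eqref{weights}, the complex
$$C=\hom(X,X)^{(2m+1)}=
\bigoplus_{a,b}\Hom_\CC\big(X_a^{(-m)},X_b^{(m)}\big)\otimes A_{ab}^{(1)}$$
is nonzero. We will show that it is not acyclic.

Write $\delta=\delta_0+x\delta_1+y\delta_2+xy\delta_3$, with each $\delta_i$ in
$\End_\CC(\bigoplus X_a)\otimes\Lambda U$. Every element of $C$ is divisible by $x$,
so its products with $x\delta_1$ and $xy\delta_3$ vanish. Since $\delta$ is
invariant, $\delta_2$ raises weights by one. Thus $\delta_2$ kills the vectors of
weight $m$, and its image has no component of weight $-m$. So the products of
elements of $C$ with $y\delta_2$, on either side, vanish too. The differential of
$C$ is therefore the graded commutator with $\delta_0$.

Now $\delta_0$ is the image of $\delta$ under the equivariant algebra map
$\Lambda V\to\Lambda U$. Hence $\delta_0^2=0$, and $\delta_0$ commutes with the
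action of $\SL_2$ on $\bigoplus X_a$. Let $\epsilon$ be its restriction to the
vectors of weight $m$, and consider the dg algebra
$$\mathcal E=\End_\CC\Big(\bigoplus_aX_a^{(m)}\Big)\otimes\Lambda U,$$
whose differential is the graded commutator with $\epsilon$. Say that
$\Hom_\CC(X_a^{(m)},X_b^{(m)})\otimes\Lambda^kU$ has \emph{class}
$k-(b-a)\in\ZZ/N$. Since $\epsilon$ has class $0$, the elements of class $-1$ form a
direct summand $\mathcal E_{-1}$ of the complex $\mathcal E$. Identifying
$X_a^{(-m)}$ with $X_a^{(m)}$ by the Weyl element gives $C=x\,\mathcal E_{-1}$. So it
suffices to show that $\mathcal E_{-1}$ is not acyclic.

If $\epsilon=0$ this is clear, because $C\neq0$. Otherwise, let $k$ be the least
exterior degree occurring in $\epsilon$; we have $k\geq1$ since $X$ is minimal.
Choose an element of $U^*$ whose contraction $\iota$ does not kill the part of
$\epsilon$ of exterior degree $k$. As $\iota$ is an odd derivation of the algebra
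$\mathcal E$, we have
$$0=\iota(\epsilon^2)=\iota(\epsilon)\,\epsilon-\epsilon\,\iota(\epsilon).$$
Thus $\iota(\epsilon)$ is a cocycle in $\mathcal E_{-1}$. It has a nonzero term of
exterior degree $k-1$, whereas every term of a coboundary has exterior degree at
least $k$. So it is not a coboundary, which contradicts \eqref{acyclic}.
\end{proof}

\begin{lem}\label{base}
If $m=0$, then $X$ is a shift of some $S_a$.
\end{lem}

\begin{proof}
By Lemma \ref{unique} only one $X_a$ is nonzero. So
$\hom(X,X)=\End_\CC(X_a)\oplus\End_\CC(X_a)\,\omega$, and the differential takes
values in the second summand. Let $-d\leq0$ be the lowest degree occurring in
$\End_\CC(X_a)$. The second summand begins in degree $N-d>1-d$, and therefore
$\Ext^{-d}(X,X)=\End_\CC(X_a)^{-d}$. Since $X$ is spherical, $d=0$ and
$\dim X_a=1$.
\end{proof}

\begin{prop}\label{reduce}
Assume $m>0$, and let $a$ be the index with $\wt X_a=m$. Then, for one of the two
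signs, the minimal model $X^\pm$ of $T_a^{\pm1}X$ satisfies
$(m(X^\pm),\mu(X^\pm))<(m,\mu)$ in the lexicographic order.
\end{prop}

\begin{proof}
Because $X$ is minimal, we have filtrations by subcomplexes
$$\hom(S_a,X)\supset\rad(S_a,X)\supset X_a\,\omega,\qquad
\hom(X,S_a)\supset\rad(X,S_a)\supset X_a^*\,\omega.$$
In each, the outer graded pieces have zero differential. The middle pieces are
$$K=\bigoplus_{b\neq a}X_b\otimes A_{ab},\qquad
K'=\bigoplus_{b\neq a}X_b^*\otimes A_{ba}.$$
Composition induces an invariant pairing of complexes $K'\otimes K\to\CC\omega$,
which is perfect since $A_{ba}\otimes A_{ab}\to\Lambda^NV$ is. Hence $H^*(K)$ and
$H^*(K')$ are dual representations of $\SL_2$, and the spaces
$$H=H^*(K)^{(m)},\qquad H'=H^*(K')^{(m)}$$
have the same dimension $h$. Likewise $M=X_a^{(m)}$ and $M'=(X_a^*)^{(m)}$ both have
dimension $\mu$. In weight $m$, the connecting maps of the two filtrations give
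complexes
$$M\xrightarrow{\ \alpha\ }H\xrightarrow{\ \beta\ }M\omega,\qquad
M'\xrightarrow{\ \alpha'\ }H'\xrightarrow{\ \beta'\ }M'\omega.$$

Now consider $C=\hom(X,X)^{(2m)}$, which is acyclic by \eqref{acyclic}. For
$b,c\neq a$ the space $\Hom_\CC(X_b,X_c)\otimes A_{bc}$ has weights at most $2m-1$,
so it does not contribute to $C$. Thus $C$ has a filtration by subcomplexes, with
three steps and with graded pieces
$$M\otimes M',\qquad \big(K^{(m)}\otimes M'\big)\oplus\big(M\otimes K'^{(m)}\big),
\qquad (M\otimes M')\,\omega.$$
Composition $\hom(S_a,X)^{(m)}\otimes\hom(X,S_a)^{(m)}\to C$ is a surjective map of
filtered complexes, and it is an isomorphism on the first two graded pieces. So the
Leibniz rule shows that the first page of the spectral sequence of $C$ is
\begin{equation}\label{page}
M\otimes M'\xrightarrow{\ u\ }(H\otimes M')\oplus(M\otimes H')
\xrightarrow{\ v\ }(M\otimes M')\,\omega,
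\end{equation}
where, up to Koszul signs, $u=(\alpha\otimes1,\,1\otimes\alpha')$ and
$v=\beta\otimes1+1\otimes\beta'$. The only later differential goes from the first
term to the last.

We claim that $h>0$. Otherwise that differential would be an isomorphism
$M\otimes M'\to(M\otimes M')\,\omega$ of degree one. This would give an automorphism
of degree $1-N\neq0$ of a nonzero finite dimensional graded space, which is
impossible.

Since $C$ is acyclic, \eqref{page} is exact in the middle. We have
$\ker u=\ker\alpha\otimes\ker\alpha'$ and
$\coker v\cong\coker\beta\otimes\coker\beta'$. The middle homology therefore has
dimension
$$\mu(h-\rk\alpha-\rk\beta)+\mu(h-\rk\alpha'-\rk\beta')
+\rk\alpha\cdot\rk\alpha'+\rk\beta\cdot\rk\beta'.$$
All four summands are nonnegative, because $\beta\alpha=0$ and $\beta'\alpha'=0$. So
all four vanish. The third shows that $\alpha=0$ or $\alpha'=0$. The first two then
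show that $\beta$ or $\beta'$, respectively, is injective.

Suppose $\beta$ is injective. The complex $\rad(S_a,X)$ has weights at most $m$, and
its cohomology in weight $m$ is $\coker\beta$, of dimension $\mu-h$. By Lemma
\ref{twistlem}, $\wt X^+_a\leq m$ and $\dim(X_a^+)^{(m)}=\mu-h<\mu$, while
$\wt X_b^+=\wt X_b<m$ for $b\neq a$. Thus $X^+$ has the required property. If
$\beta'$ is injective, the same argument applied to $\rad(X,S_a)$ shows that $X^-$
does, since dualizing does not change the dimensions of weight spaces.
\end{proof}

\begin{example}
For $X=T_0S_1$ we have $X_0=V$ and $X_1=\CC$, so $a=0$ and $m=\mu=h=1$. The map
$\alpha$ is an isomorphism, being induced by the evaluation map. Hence $\alpha'=0$
and $\beta'$ is injective, and the proof selects $T_0^{-1}$, as it should.
\end{example}

\begin{proof}[Proof of Theorem \ref{sphthm}]
By Lemma \ref{eqlem}, a spherical object has an equivariant minimal model $X$. The
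twisted complexes $X^\pm$ are again equivariant, minimal and spherical. Applying
Proposition \ref{reduce} repeatedly, we reach $m=0$. Then Lemma \ref{base} gives
\begin{equation}\label{orbit}
X\cong w(S_a)[k]\qquad\hbox{for some } w\in F,\ a\in\ZZ/N,\ k\in\ZZ.
\end{equation}
By Lemma \ref{rotation}, $F\subset\Gamma$ and $S_a$ lies in the $\Gamma$-orbit of
$S_0=\OO_P$.
\end{proof}

\subsection{The tree of spherical objects}\label{tree}

Freeness criteria for groups generated by twists are due to Keating \cite{Ke} and
to J.~Kim (see the account in \cite[\S1.3]{BaK}). We need a more precise statement,
which reads off the length of a word from a weight.

\begin{lem}\label{length}
Let $a_0,\ldots,a_\ell\in\ZZ/N$ with $a_i\neq a_{i-1}$, let $k_1,\ldots,k_\ell$ be
nonzero integers, and let $X$ be the $\SL(V)$-equivariant minimal model of
$T_{a_\ell}^{k_\ell}\cdots T_{a_1}^{k_1}S_{a_0}$. Then:
\begin{itemize}
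\item[(a)] $\wt X_{a_\ell}=\ell$, and $\wt X_b<\ell$ for $b\neq a_\ell$;
\item[(b)] $\wt\Ext^*(S_b,X)=\ell+1$ for $b\neq a_\ell$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) is clear for $\ell=0$. Assume (a) holds for $X$, put $a=a_\ell$, and fix
$b\neq a$. Let $X'$ be any equivariant minimal twisted complex with $X'_c=X_c$ for
$c\neq b$ and $\wt X'_b\leq\ell$. By \eqref{weights}, $\hom(S_b,X')$ has weights at
most $\ell+1$, and its part of weight $\ell+1$ is $X_a^{(\ell)}\otimes A_{ba}^{(1)}$.
The differential vanishes on this part, because $\omega\wedge A_{ba}=0$. Hence, as
graded spaces,
\begin{equation}\label{top}
\Ext^*(S_b,X')^{(\ell+1)}=X_a^{(\ell)}\otimes A_{ba}^{(1)}\neq0.
\end{equation}
Taking $X'=X$ proves (b).

Now let $X'$ be the minimal model of $T_b^kX$, with $k\neq0$. Repeated use of Lemma
\ref{twistlem} gives $X'_c=X_c$ for $c\neq b$, and $\wt X'_b\leq\ell+1$. The
functors \eqref{twists} act equivariantly on morphisms, and
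$T_b^kS_b\cong S_b[k(1-N)]$. So, as graded representations,
$$\Ext^*(S_b,X')\cong\Ext^*(S_b,X)[k(1-N)].$$
If we had $\wt X'_b\leq\ell$, then \eqref{top} would apply to both $X$ and $X'$, and
$X_a^{(\ell)}\otimes A_{ba}^{(1)}$ would be isomorphic to a nontrivial shift of
itself. Thus $\wt X'_b=\ell+1$. This is (a) for $X'$, and it completes the
induction.
\end{proof}

\begin{cor}\label{free}
The group $F$ is free on the $N$ generators $T_a$. The rule
$w\langle T_a\rangle\mapsto w(S_a)$ is a bijection from
$\coprod_aF/\langle T_a\rangle$ to the set of spherical objects of $\DD$, taken up
to isomorphism and shift.
\end{cor}

\begin{proof}
If $\ell\geq1$ in Lemma \ref{length}, then $\dim X_{a_\ell}\geq2$, so $X$ is not a
shift of any $S_b$. Hence a reduced word in the $T_a$ takes $S_c$ to a shift of some
$S_b$ only if the word is a power of $T_c$, in which case $b=c$. This gives freeness
and injectivity. Surjectivity is \eqref{orbit}.
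\end{proof}

Consider the graph whose \emph{black} vertices are the elements $w\in F$ and whose
\emph{white} vertices are the cosets $w\langle T_a\rangle$, each coset being joined
to its elements. This is the Bass--Serre tree of the free product
$F=\langle T_0\rangle*\cdots*\langle T_n\rangle$. By Corollary \ref{free}, its white
vertices are the spherical objects up to shift.

\begin{lem}\label{adjacent}
If $X,X'\in\DD$ are spherical and $\dim\Ext^*(X,X')=N$, then the corresponding white
vertices have a common neighbor.
\end{lem}

\begin{proof}
The two vertices are distinct, since $N>2$. After applying an element of $F$ and
shifting, we may assume that $X=S_b$, and that $X'$ is as in Lemma \ref{length} with
$a_\ell\neq b$. Then $\Ext^*(X,X')$ is an $N$-dimensional representation of $\SL(V)$
whose largest weight for our $\SL_2$ is $\ell+1$. The only nontrivial
representations of $\SL(V)$ of dimension $N$ are $V$ and $V^*$, and for both the
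largest weight is $1$. So $\ell=0$, and both vertices are joined to $1\in F$.
\end{proof}

\begin{prop}\label{frame}
Let $\Phi$ be any autoequivalence of $\DD$. There are unique $w\in F$,
$j\in\{0,\ldots,n\}$ and $k\in\ZZ$ such that $\Phi(S_a)\cong w\tau^j(S_a)[k]$ for
all $a$.
\end{prop}

\begin{proof}
The objects $\Phi(S_a)$ give $N$ distinct white vertices $v_a$. Since
$\dim A_{a,a+1}=N$, Lemma \ref{adjacent} provides a black vertex $w_a$ joined to
both $v_a$ and $v_{a+1}$. The walk
$$w_a,\ v_{a+1},\ w_{a+1},\ \ldots,\ v_{a-1},\ w_{a-1}$$
connects two neighbors of $v_a$ and avoids $v_a$. In a tree this forces
$w_a=w_{a-1}$. So all the $w_a$ equal a single $w\in F$, and
$$w^{-1}\Phi(S_a)\cong S_{\pi(a)}[k_a]$$
for some permutation $\pi$ of $\ZZ/N$ and some integers $k_a$.

The space $A_{\pi(a),\pi(a+1)}$ has dimension $N$, so $\pi(a+1)=\pi(a)\pm1$. The
sign does not depend on $a$, since $\pi(a+2)\neq\pi(a)$. Recall that $A_{a,a+1}$
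lies in degree $1$ and $A_{a,a-1}$ in degree $N-1$. If the sign were negative,
comparing degrees would give $k_{a+1}-k_a=N-2$ for all $a$. Summing over $a$ would
give $N(N-2)=0$, which is false. So the sign is positive, and comparing degrees
gives $k_{a+1}=k_a$. Existence now follows from Lemma \ref{rotation}.

For uniqueness, note that $w$ must be the common neighbor of $v_0$ and $v_1$. Then
$j$ and $k$ are determined by $w^{-1}\Phi(S_0)$.
\end{proof}

\begin{rem}
When $n=2$, the stability conditions with heart $\mathcal A$ lie in the component
studied in \cite{BM}, and $\Gamma$ preserves that component. An autoequivalence
which fixes every $S_a$ fixes these stability conditions. Thus the case $n=2$ of
Proposition \ref{frame} gives the statement conjectured in \cite{BM} and recalled in
the introduction.
\end{rem}

\subsection{Autoequivalences of $D^b(Y)$}\label{autsect}

To pass from $\DD$ to $D^b(Y)$ we need two lemmas. We will use the following fact
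\cite[Lemma 4.5]{Hu}: an object $E$ supported at one closed point, with
$\Hom(E,E)=\CC$ and $\Ext^{<0}(E,E)=0$, is a shift of a skyscraper sheaf.

\begin{lem}\label{support}
Every $\Phi\in\Aut D^b(Y)$ restricts to an autoequivalence of $\DD$. Moreover, for
$y\notin P$ the object $\Phi(\OO_y)$ is a shift of $\OO_{y'}$ for some $y'\notin P$.
\end{lem}

\begin{proof}
For $E\in D^b(Y)$, the space $\Hom(E,E)$ is a finitely generated module over
$H^0(\OO_Y)=R^{\mu_N}$. Its support is the image in $V/\mu_N$ of the support of $E$.
So $E$ has proper support if and only if $\dim\Hom(E,E)<\infty$, and $\Phi$
preserves this property.

An indecomposable object with proper support either lies in $\DD$ or is supported at
a single point outside $P$. In the second case its Euler pairing with every object
of proper support is zero. Since $\chi(S_a,S_{a+1})=-N$, we get $\Phi(S_a)\in\DD$,
and hence $\Phi(\DD)\subset\DD$. The same holds for $\Phi^{-1}$, so $\Phi(\DD)=\DD$.
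Therefore, for $y\notin P$, the object $\Phi(\OO_y)$ is supported at a single point
outside $P$, and the fact quoted above applies.
\end{proof}

\begin{lem}\label{fixing}
If $\Psi\in\Aut D^b(Y)$ and $\Psi(S_a)\cong S_a$ for all $a$, then $\Psi\cong g_*$
for some $g\in\Aut(Y)$.
\end{lem}

\begin{proof}
Fix $0\leq i\leq n$, and regard $E=\Psi(\OO_Y(i))$ as an equivariant complex on $V$.
By Lemma \ref{support} applied to $\Psi^{-1}$, the space $\Ext^*(E,\OO_y)$ has
dimension one for each $y\notin P$. By hypothesis,
$\Ext^*(E,S_a)\cong\Ext^*(\OO_Y(i),S_a)$ for all $a$. So the derived fiber of $E$ at
every closed point of $V$ has dimension one, and $E$ is a shift of an equivariant
line bundle. Such an object is determined by its fiber at the origin. Hence
$E\cong\OO_Y(i)$.

Being of Fourier--Mukai type, $\Psi$ is given by a complex of $\Pi$-bimodules. By
what we just showed, this complex is the bimodule attached to an automorphism
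$\theta$ of
$$\Pi=\bigoplus_{0\leq i,j\leq n}\Hom(\OO_Y(i),\OO_Y(j))$$
which preserves each summand. Now $\theta$ induces an automorphism of the center
$R^{\mu_N}$. This lifts to an automorphism of $Y$, because $Y$ is the blow up of the
singular point of $V/\mu_N$. Automorphisms of $Y$ preserve $P$, so they fix every
$S_a$. After composing $\Psi$ with one of them, we may therefore assume that
$\theta$ is $R^{\mu_N}$-linear.

Each $\Hom(\OO_Y(i),\OO_Y(j))$ is a finitely generated torsion free module of rank
one over the normal domain $R^{\mu_N}$. So $\theta$ acts on it by a unit, that is,
by a constant $c_{ij}\in\CC^*$. Since $c_{ij}c_{jl}=c_{il}$, we have
$c_{ij}=c_{0j}/c_{0i}$. Thus $\theta$ is inner, and $\Psi$ is isomorphic to the
identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{autthm}]
(a) By Lemmas \ref{rotation} and \ref{fixing}, $\tau^N\cong g_*$ for some
$g\in\Aut(Y)$. Since $\tau$ fixes $\OO_y$ for all $y\notin P$, the automorphism $g$
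is the identity. So $\Gamma$ is a quotient of $\langle T,\tau\mid\tau^N=1\rangle$.
Each element of the latter group can be written as $w\tau^j$, with $0\leq j\leq n$
and with $w$ a reduced word in the $N$ conjugates $\tau^aT\tau^{-a}$. By Corollary
\ref{free} and the uniqueness in Proposition \ref{frame}, distinct such expressions
give distinct elements of $\Gamma$.

(b) By Lemma \ref{support}, Proposition \ref{frame} and Lemma \ref{fixing}, every
$\Phi\in\Aut D^b(Y)$ has the form $\gamma\circ[k]\circ g_*$, with $\gamma\in\Gamma$,
$k\in\ZZ$ and $g\in\Aut(Y)$. Proposition \ref{frame} shows that $\gamma$ and $k$ are
unique, and then $g$ is determined by the action on skyscrapers. Finally,
automorphisms of $Y$ preserve $\OO_P$ and $\OO_Y(1)$, so they commute with $T$ and
$L$. Thus the product is direct.
\end{proof}

\renewcommand{\thethm}{\thesection.\arabic{thm}}
\setcounter{thm}{0}

\section{Application to projective varieties}\label{appls}

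An autoequivalence of a smooth projective variety is recognized as standard by its
effect on points. We first restate Proposition \ref{frame} in those terms.

\begin{prop}\label{points}
Let $\Phi$ be any autoequivalence of $\DD$. There are $w\in F$ and $k\in\ZZ$ such
that, for each $y\in P$, we have $w^{-1}\Phi(\OO_y)\cong\OO_{y'}[k]$ for some
$y'\in P$.
\end{prop}

\begin{proof}
Since $F$ is normal in $\Gamma$ and contains $T$, we have $\tau^j\in FL^j$. So by
Proposition \ref{frame} we can write $\Phi=w\circ L^j\circ[k]\circ\Psi$, where
$w\in F$ and $\Psi$ fixes every $S_a$. As $L$ fixes skyscrapers, it suffices to show
that $\Psi$ takes skyscrapers to skyscrapers.

Under the equivalence of \S\ref{mckay}, the skyscraper at $y\in P$ becomes the
structure sheaf $\CC[t]/(t^N)$ of the subscheme of length $N$ at the origin of the
line $y\subset V$, twisted by a fixed character. This object of $\mathcal A$ has each
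$S_a$ exactly once as a composition factor, and $S_1$ is its only simple quotient.

Conversely, an object of $\mathcal A$ with these two properties is the twist, by the
same character, of a quotient ring $R/I$ in which each character of $\mu_N$ occurs
once. The images in $R/I$ of the linear forms are then all proportional. So
$R/I=\CC[t]/(t^N)$ is of the above form.

The functor $\Psi$ restricts to an autoequivalence of $\mathcal A$ fixing the simple
objects. It therefore preserves both properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{projthm}]
Let $f:Z\to W$ be the blow up, so that $\omega_Z=f^*\omega_W$. For $p\in W$, let
$\DD_p\subset D^b(Z)$ be the subcategory of objects supported on $f^{-1}(p)$. It is
the bounded derived category of coherent sheaves with this support, so it depends
only on the formal neighborhood of the fiber. For each singular point $p$ we may thus
fix an equivalence $\DD_p\cong\DD$, induced by an isomorphism of formal
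neighborhoods.

(a) Let $F_i$ be the group generated by the twists along the $\Omega^a_{P_i}(a)$. It
acts on the objects supported on $P_i$ as $F$ acts on those of $\DD$, and it fixes
the objects supported away from $P_i$. Twists along objects with disjoint supports
commute. So by Corollary \ref{free} each $F_i$ is free of rank $N$, and
$B=F_1\times\cdots\times F_r$. By \eqref{orbit}, $F_i$ contains the twist along every
spherical object supported on $P_i$. Automorphisms of $Z$ descend to $W$, which is
the canonical or anticanonical model of $Z$, so they permute the $P_i$. Hence
$\Aut(Z)$ and $\Pic(Z)$ normalize $B$, and normality will follow from (b).

(b) Let $\Phi\in\Aut D^b(Z)$, and choose $e=\pm1$ so that $\omega_W^e$ is ample.
Since $\Phi$ commutes with the Serre functor, it induces a graded automorphism $\phi$
of the ring $\bigoplus_{j\geq0}H^0(Z,\omega_Z^{ej})$. Moreover, $\Phi$ carries the
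multiplication map $s:E\to E\otimes\omega_Z^{ej}$ to multiplication by $\phi(s)$ on
$\Phi(E)$; see \cite[Proposition 6.1]{Hu} and \cite{To}. An object is supported on
the zero locus of $s$ if and only if some power of $s$ acts on it by zero. Since $W$
is the Proj of this ring, there is an automorphism $g$ of $W$ such that
$\Phi(\DD_p)=\DD_{g(p)}$ for all $p\in W$.

If $z\in Z$ lies over a smooth point of $W$, then $\Phi(\OO_z)$ is supported at one
point, so it is a shift of a skyscraper. If $p$ is singular, so is $g(p)$, and
Proposition \ref{points} applies to $\Phi:\DD_p\to\DD_{g(p)}$. Treating the singular
points one at a time, we find $b\in B$ such that $b^{-1}\Phi$ takes every skyscraper
on $Z$ to a shift of a skyscraper. This shift is locally constant in the point
\cite[Corollary 6.14]{Hu}, hence constant. An autoequivalence taking skyscrapers to
skyscrapers is the composition of an automorphism and a tensor product with a line
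bundle \cite[Corollary 5.23]{Hu}. This proves (b).
\end{proof}

\begin{example}
The weighted projective space $W=\PP(1,\ldots,1,N)$ of dimension $N$ has ample
anticanonical bundle and a single singular point, which is of the required type.
Here $Z$ is the $\PP^1$-bundle $\PP(\OO\oplus\OO(-N))$ over $\PP^n$, the analogue in
higher dimension of the Hirzebruch surface ${\bf F}_2$. By Theorem \ref{projthm},
$\Aut D^b(Z)$ is generated by $\Aut(Z)$, $\Pic(Z)$, the shift and a free normal
subgroup of rank $n+1$.
\end{example}

\end{document}
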